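# Indices of canonical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the index of a canonical singularity is bounded in terms of its dimension and multiplicity. The bound is exponential in the multiplicity, and this rate of growth is optimal.

## 1. Introduction

The index of a canonical singularity, introduced by Reid [R], is the least positive integer $r$ such that $rK_X$ is Cartier. It controls the denominators of all discrepancies, and bounding it by geometric invariants is a basic problem of minimal model theory. We show that the dimension and the multiplicity suffice:

**Main Theorem.** *Let $(X,x)$ be a germ of a normal Cohen–Macaulay complex algebraic variety of dimension $d$ and multiplicity $e$. Assume that $(X,\Delta)$ is log canonical for some effective $\mathbb Q$-divisor $\Delta$. Then the classes of the $\mathbb Q$-Cartier Weil divisors which are Cartier in codimension $2$ form a subgroup of $\operatorname{Cl}(\mathcal O_{X,x})$ of order at most*

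$$2^{22(d-1)^2e}.$$

*In particular, this number bounds the index of every canonical singularity of dimension $d$ and multiplicity $e$.*

A divisor is called Cartier in codimension $2$ if it is Cartier outside a closed subset of codimension at least $3$. Canonical singularities are Cohen–Macaulay, and are Du Val in codimension $2$, so the first assertion implies the second. A rational singularity of embedding dimension $n$ satisfies $e\le\binom{n-1}{d-1}$ ([HW]), so the index is also bounded by the embedding dimension alone.

Shokurov conjectured that the index is bounded by the dimension and the minimal log discrepancy (cf. [Kk]), and that minimal log discrepancies satisfy the ascending chain condition. Known cases of the first conjecture include terminal and strictly canonical threefold singularities ([Kw], [Kk]), toric singularities ([A]) and quotient singularities ([NS]). Our theorem proves both statements, in every dimension, for canonical singularities of bounded multiplicity. In fact, their minimal log discrepancies take only finitely many values (Theorem 7). We do not prove the conjectures without a bound on the multiplicity.

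Cartier indices of log terminal singularities were previously known to be bounded in a bounded family ([HJ]), or when the normalized volume is bounded away from zero ([XZ]). Neither condition follows from a bound on the multiplicity, as the terminal double points $xy=z^n+w^n$ show. We also bound the order of the local fundamental group of a log terminal singularity of dimension at least $3$ by its dimension and multiplicity (Theorem 6).

The proof takes place on a general surface section $S$ through $x$. The divisors in question become Cartier on a nearby section, and this forces their local Riemann–Roch corrections on $S$ to be nonnegative. This step is a variant of an argument for smoothings of surface singularities (cf. [LW], [Bl]). It leaves boundedly many numerical classes on the minimal resolution of $S$, although the number of exceptional curves is not bounded. The numerically trivial classes are then counted by the exterior algebra method of Lovász [L] and Füredi [F].

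## 2. Proof of the Main Theorem

The group in the theorem is trivial if $d\le2$ or if $X$ is smooth at $x$, so we exclude these cases. It is an abelian torsion group, hence it is enough to bound the order of each finite subgroup $G$.

We take $X$ affine and shrink it around $x$ whenever necessary. We represent the elements of $G$ by Weil divisors, all Cartier outside a closed subset $\Sigma$ of codimension at least $3$.

Let $\mathfrak m$ be the ideal of $x$, and let $\mu:W\to X$ be a log resolution of $(X,\Delta)$ and $\mathfrak m$. Thus the exceptional locus and the strict transform of $\operatorname{Supp}\Delta$ form a simple normal crossing divisor $\Theta$. We write

$$\mathfrak m\mathcal O_W=\mathcal O_W(-F),\qquad K_W+\Delta_W=\mu^*(K_X+\Delta).$$

Let $h_1,\dots,h_{d-2}$ be general linear combinations of a set of generators of $\mathfrak m$. Then $\mu^*\operatorname{div}(h_i)=H_i+F$, where the $H_i$ are general members of a free linear system. We set

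$$T=\{h_1=\dots=h_{d-3}=0\},\qquad S=T\cap\{h_{d-2}=0\},\qquad S'=H_1\cap\dots\cap H_{d-2}.$$

By Bertini's theorem, $T$ and $S$ have the expected dimensions and are regular in codimension $1$. They are Cohen–Macaulay, hence normal. After shrinking $X$, we have the following.

(1) $T$ is a normal threefold with $T\cap\Sigma\subset\{x\}$, and $S$ is a normal surface. The set $S\setminus\{x\}$ is smooth and does not meet the image of the exceptional locus of $\mu$.

(2) $S'$ is smooth and transversal to all strata of $\Theta$, and $S'\to S$ is a resolution of singularities.

(3) $-(F|_{S'})^2=-(-F)^d=e$.

Since $X$ is singular at $x$, so is $S$. Let $\pi:Y\to S$ be the minimal resolution, and let $E=\sum E_i$ be its reduced exceptional divisor, which is connected. Nefness and numerical equivalence $\equiv$ always refer to the curves $E_i$. The divisor $K=K_Y$ is nef.

On exceptional $\mathbb Q$-divisors, we use the positive definite form

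$$\langle A,B\rangle=-A\cdot B,\qquad \|A\|^2=-A^2.$$

Recall that such a divisor $A$ is effective if $-A$ is nef.

Let $Z$ and $\Delta_Y$ be the direct images on $Y$ of $F|_{S'}$ and $\Delta_W|_{S'}$. Then $Z\ge E$, and $-Z$ is nef. Direct image is an orthogonal projection for the above form, so $\|Z\|^2\le e$ by (3). Since $H_i\sim-F$, adjunction gives

$$K+\Delta_Y+(d-2)Z\equiv0.$$

Let $\Delta_Y^{\rm ex}$ be the exceptional part of $\Delta_Y$. We have $\Delta_Y^{\rm ex}\le E$ by log canonicity and (2). The remaining part of $\Delta_Y$ is effective by (1), hence nef. Define the exceptional $\mathbb Q$-divisor $Z_K$ by $K+Z_K\equiv0$. Both $-Z_K$ and $Z_K-\Delta_Y^{\rm ex}-(d-2)Z$ are nef, so we obtain:

(4) $0\le Z_K\le\Delta_Y^{\rm ex}+(d-2)Z\le(d-1)Z$.

We put

$$C=(d-1)Z,\qquad k=(d-1)^2e.$$

Since $-C$ is nef and $K\cdot C=-Z_K\cdot C$, it follows that:

(5) $C\ge2E$, $\;C\ge Z_K$, and $K\cdot C\le\|C\|^2\le k$.

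Next we recall the cyclic cover attached to a reflexive module $M$ of rank one over a normal local $\mathbb C$-algebra $R$. If the class of $M$ has order exactly $r$, then a trivialization of the reflexive power $M^{[r]}$ makes

$$\widetilde R=\bigoplus_{j=0}^{r-1}M^{[j]}$$

into a ring. It is normal, being reflexive and étale in codimension $1$ over $R$. It is also local, because $M^{[j]}\cdot M^{[r-j]}$ lies in the maximal ideal of $R$ for $0<j<r$.

Apply this to $R=\mathcal O_{X,x}$ and an element of $G$ of order $r>1$. The completion of $\widetilde R$ is a local domain of dimension $d$. By Grothendieck's connectedness theorem ([G, XIII, 2.1]), its quotient by the $d-2$ elements $h_i$ has connected punctured spectrum. If $M$ were trivial on $S\setminus\{x\}$, the cover there would be given by an $r$-th root of a unit of $\mathcal O_{S,x}$. It would therefore split after completion, a contradiction. Hence:

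(6) Restriction to $S\setminus\{x\}$ defines an injective homomorphism $G\to\operatorname{Cl}(\mathcal O_{S,x})$.

We identify $G$ with its image. Line bundles on $Y$ are considered up to shrinking $S$ around $x$.

**Definition 1.** For a line bundle $L$ on $Y$, let $h^1(L)$ be the length of $R^1\pi_*L$. Let $A$ be the exceptional $\mathbb Q$-divisor such that $L\equiv-A$. We define

$$\delta(L)=\tfrac12(A^2+K\cdot A)+h^1(L)-h^1(\mathcal O_Y).$$

For a reflexive sheaf $M$ of rank one on $S$, we put $L_M=(\pi^*M)^{**}$. This is a line bundle with $\pi_*L_M=M$, and it is generated by global sections outside finitely many points.

**Theorem 2.** *Let $L$ be a line bundle on $Y$. If $\pi_*L$ is reflexive and represents a nontrivial element of $G$, then $\delta(L)\ge0$.*

*Proof.* Let $r\ge2$ be the order of this element. By (1), it gives a line bundle $N$ on $T\setminus\{x\}$ whose $r$-th power is trivial.

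We choose a normal proper variety $\overline T\supset T$ such that $h_{d-2}$ extends to a morphism $h:\overline T\to\mathbb P^1$, and $N$ extends to a line bundle on $\overline T\setminus\{x\}$. Starting from any compactification, this is achieved by normalized blow-ups which do not change $T$. We denote the extension by $N$ again, and put $\overline S=h^{-1}(0)$, a proper scheme containing $S$ as an open subscheme.

For $j\ge0$, let $N_j$ be the reflexive extension of $N^j$ to $\overline T$. It is torsion free, hence flat over $\mathbb P^1$. Therefore

$$\chi(\overline S,N_j|_{\overline S})=\chi(h^{-1}(1),N^j)$$

is a polynomial in $j$.

Let $M_j$ be the sheaf on $\overline S$ obtained from $N_j|_{\overline S}$ by taking the reflexive hull at $x$. Since $N_j$ has depth at least $2$ at $x$, the map $N_j|_{\overline S}\to M_j$ is injective. Let $\ell_j\ge0$ be the length of its cokernel. We have $\ell_0=0$ and $\ell_{j+r}=\ell_j$.

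We now compute $\chi(M_j)$ on the resolution. Let $\overline Y$ be the proper scheme obtained by gluing $Y$ to $\overline S\setminus\{x\}$. The bundles $L$ and $N$ glue to a line bundle $\overline L$ on $\overline Y$. Choose integral exceptional divisors $B_j$ such that each

$$L_j=L^j(B_j)$$

has reflexive direct image. Since $M_{j+r}\simeq M_j$ near $x$, we can arrange that $B_0=B_1=0$ and $L_{j+r}\simeq L_j$ on $Y$.

Write $L\equiv-A$ and $q(B)=\frac12B\cdot(B-K)$. The scheme $\overline Y$ is smooth near $E$. Adding or subtracting one exceptional curve at a time, we get

$$\chi(\overline L^j(B_j))-\chi(\overline L^j)=q(B_j)+jL\cdot B_j=q(B_j-jA)-q(-jA).$$

On the other hand, $\chi(M_j)=\chi(\overline L^j(B_j))+h^1(L_j)$ and $L_j\equiv B_j-jA$. Thus

$$\delta(L_j)-\ell_j=\chi(N_j|_{\overline S})-\chi(\overline L^j)+q(-jA)-h^1(\mathcal O_Y).$$

The right side is a polynomial in $j$. The left side is periodic and vanishes at $j=0$. Hence both vanish identically, and $\delta(L)=\ell_1\ge0$. $\square$

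**Remark 3.** Suppose that $S$ has a Du Val singularity of type $A_{n-1}$. If $L$ has degree $1$ on the $j$-th curve of the chain and degree $0$ on the others, then $\delta(L)=-j(n-j)/2n$. So Theorem 2 excludes all the nontrivial classes. The next lemma extends this observation to the long chains of $(-2)$-curves on an arbitrary $Y$.

Let $G_0\subset G$ be the subgroup of those classes which extend to numerically trivial line bundles on $Y$.

**Lemma 4.** $[G:G_0]\le2^{18k}$.

*Proof.* For $M\in G$, put $n_i=L_M\cdot E_i$. These integers are nonnegative and determine the coset of $M$ modulo $G_0$. We shall count the possible vectors $(n_i)$.

A general section of $L_M$ does not vanish identically on any $E_i$. The cokernel of the corresponding map $\mathcal O_Y\to L_M$ thus has support finite over $S$, and $h^1(L_M)\le h^1(\mathcal O_Y)$. Write $L_M\equiv-A$. We have $\delta(L_M)\ge0$, by Theorem 2 if $M$ is nontrivial and obviously otherwise. Together with (5), this gives

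$$\|A\|^2\le K\cdot A=Z_K\cdot L_M\le C\cdot L_M=\langle C,A\rangle\le\|C\|\,\|A\|.$$

Hence $\|A\|\le\|C\|$, and we conclude that

$$\|A\|^2\le k,\qquad \sum n_i\le\tfrac12C\cdot L_M\le\tfrac12k.$$

Let $s$ be the number of curves $E_i$ with $K\cdot E_i>0$. By (5), we have $s\le K\cdot E\le k/2$. The other curves are $(-2)$-curves. Let $c$ be the number of connected components of their union. Each component is of type $A$, $D$ or $E$.

We claim that $c\le3k$. If $s=0$, then $c=1$. Otherwise every component meets a curve $E_i$ with $K\cdot E_i>0$. Suppose that such an $E_i$ meets $c_i$ components, and choose in each of them one curve $\Gamma_j$ which meets $E_i$. The $\Gamma_j$ are disjoint, so

$$0>\Bigl(E_i+\tfrac12\sum_j\Gamma_j\Bigr)^2\ge E_i^2+\tfrac12c_i.$$

By adjunction, $-E_i^2\le K\cdot E_i+2\le3K\cdot E_i$. Summing over these $i$, we get $c\le6K\cdot E\le3k$, as claimed.

Each component consists of a chain and at most one further curve. We fix such a chain in each component. To the $j$-th curve of a chain of length $m$ we assign the weight $\min(j,m+1-j)$. To each of the remaining curves of $E$, of which there are at most $c+s$, we assign the weight $1$. Let $w_i$ be the weight of $E_i$.

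Define $E_i^*$ by $\langle E_i^*,E_j\rangle=\delta_{ij}$. These divisors are effective, so $\langle E_i^*,E_j^*\rangle\ge0$. Since $A=\sum n_iE_i^*$, we have

$$\|A\|^2\ge\sum n_i\|E_i^*\|^2.$$

Suppose that $E_i$ lies on one of the chains. Let $B$ be the divisor with coefficients $1,2,\dots,w_i,\dots,2,1$ on the $2w_i-1$ consecutive curves centered at $E_i$. Then $\|B\|^2=2w_i$ and $\langle E_i^*,B\rangle=w_i$. The Cauchy–Schwarz inequality gives $\|E_i^*\|^2\ge w_i/2$. Therefore

$$\sum n_iw_i\le2\|A\|^2+\sum n_i\le\tfrac52k.$$

Each weight occurs at most twice on a chain, and $\prod_{w\ge1}(1-2^{-w})^{-1}<4$. So the number of vectors of nonnegative integers which satisfy the last inequality is at most

$$2^{5k/2}\prod_i(1-2^{-w_i})^{-1}\le2^{5k/2}\cdot4^{2c}\cdot2^{c+s}\le2^{18k}.\qquad\square$$

**Lemma 5.** $|G_0|\le2^{4k}$.

*Proof.* A numerically trivial extension is unique, because the intersection form is negative definite. Thus we may regard $G_0$ as a finite subgroup of $\operatorname{Pic}(Y)$.

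Let $L\in G_0$ have order $r>1$. If $\sigma$ is a section of $L$ on $Y\setminus E$, then $\sigma^r$ is a function on $S\setminus\{x\}$. This function extends to $Y$, and hence so does $\sigma$. Thus $\pi_*L$ is reflexive, and Theorem 2 gives

$$h^1(L)\ge h^1(\mathcal O_Y).$$

Moreover, $L|_E$ is nontrivial. Indeed, consider the étale cyclic cover of $Y$ defined by $L$. Its Stein factorization over $S$ is the cyclic cover attached to $\pi_*L$, which has only one point over $x$. So the inverse image of $E$ is connected. If $L|_E$ were trivial, this inverse image would be defined by an $r$-th root of a nonzero constant, and would be disconnected.

The curve $E$ is reduced and connected, and $L$ has degree zero on each component. It follows that $H^0(E,L)=0$.

We use the following vanishing theorem ([Ko, Theorem 10.4]): if $H\equiv K+P+B$ for a line bundle $H$, a nef $\mathbb Q$-divisor $P$ and an exceptional $\mathbb Q$-divisor $B$ with coefficients in $[0,1)$, then $R^1\pi_*H=0$.

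For every numerically trivial $L$, this applies to $L(-\lfloor Z_K\rfloor)$. By (4) and (5), the map $R^1\pi_*L(-C)\to R^1\pi_*L$ factors through $R^1\pi_*L(-\lfloor Z_K\rfloor)=0$. Hence $h^1(C,L)=h^1(L)$. Since $\chi(C,L)=\chi(C,\mathcal O_C)$, we obtain

$$h^0(C,L)\ge h^0(C,\mathcal O_C)\qquad\text{for all }L\in G_0.$$

Let $\mathcal I\simeq\mathcal O_{C-E}(-E)$ be the kernel of $\mathcal O_C\to\mathcal O_E$, and put $a=h^0(C,\mathcal O_C)-1$. As $H^0(E,\mathcal O_E)$ consists of the constants, the preceding results give

$$h^0(\mathcal I)=a,\qquad h^0(\mathcal I\otimes L)\ge a+1\quad\text{for nontrivial }L\in G_0.\tag{$*$}$$

We shall realize all these spaces inside one vector space. A line bundle $H$ on $C$ is generated by global sections if $H\cdot B\ge2p_a(B)$ for every divisor $B$ with $0<B\le C$ ([CFHR, Theorem 1.1]). If $H\equiv2K$, then

$$H\cdot B-2p_a(B)=K\cdot B-B^2-2\ge0,$$

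because $K\cdot B-B^2$ is positive and even. So for each $L\in G_0$ we can choose sections

$$\sigma_L\in H^0(C,L^{-1}(2K)),\qquad\tau_L\in H^0(C,L(2K))$$

with finite zero sets, such that no $\sigma_L$ has a common zero with any $\tau_{L'}$.

Let $V=H^0(\mathcal I(4K))$. By the vanishing theorem and (5),

$$\dim V\le h^0(C,4K)=\chi(C,4K)=\tfrac72K\cdot C-\tfrac12C^2\le4k.$$

Consider the subspaces of $V$ given by

$$U_L=\sigma_L\cdot H^0(\mathcal I\otimes L(2K)),\qquad U'_L=\tau_L\cdot H^0(\mathcal I\otimes L^{-1}(2K)).$$

The sheaf $\mathcal I$ has no embedded points, so multiplication by the chosen sections is injective. Since $\sigma_L$ and $\tau_{L'}$ have no common zero,

$$U_L\cap U'_{L'}=\sigma_L\tau_{L'}\cdot H^0(\mathcal I\otimes L\otimes L'^{-1}).$$

By $(*)$, this intersection has dimension $a$ if $L=L'$, and dimension greater than $a$ otherwise. Hence, for a general subspace $V'\subset V$ of codimension $a$,

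$$U_L\cap U'_{L'}\cap V'=0\quad\text{if and only if}\quad L=L'.$$

Let $u_L,u'_L\in\bigwedge V'$ be the exterior products of bases of $U_L\cap V'$ and $U'_L\cap V'$, respectively. Then $u_L\wedge u'_{L'}\ne0$ if and only if $L=L'$. So the $u_L$ are linearly independent, and

$$|G_0|\le\dim\textstyle\bigwedge V'\le2^{4k}.\qquad\square$$

*Proof of Main Theorem.* By (6) and Lemmas 4 and 5, every finite subgroup $G$ of the group in question satisfies

$$|G|=[G:G_0]\,|G_0|\le2^{22k}=2^{22(d-1)^2e}.$$

An abelian torsion group is the directed union of its finite subgroups, so the whole group satisfies the same bound. If $X$ has canonical singularities, we take $\Delta=0$. The class of $K_X$ then belongs to this group, and its order is the index. $\square$

For log terminal singularities, the result extends to covers which are not abelian.

**Theorem 6.** *For each $d\ge3$ there is a constant $c_d$ with the following property. Let $(X,\Delta)$ be a Kawamata log terminal pair of dimension $d$, and let $x\in X$ be a point of multiplicity $e$. Let $(\widetilde X,\widetilde x)\to(X,x)$ be a finite Galois morphism of normal germs which is étale in codimension $2$. Then its degree is at most $c_d^{\,e}$. In particular, the fundamental group of the link of $x$ has order at most $c_d^{\,e}$.*

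*Proof.* The fundamental group of the smooth locus of a small neighborhood of $x$ is finite ([Br]). It has a normal abelian subgroup whose index is at most a constant $J$ depending only on $d$ ([BFMS]). The Galois group is a quotient of this group, so it has an abelian subgroup $\Gamma$ of index at most $J$.

Let $(X',x')=(\widetilde X,\widetilde x)/\Gamma$. Both $\widetilde X\to X'$ and $X'\to X$ are étale in codimension $2$. Hence $X'$, with the pull-back of $\Delta$, is Kawamata log terminal, and in particular Cohen–Macaulay. Its multiplicity is at most that of the ideal $\mathfrak m\mathcal O_{X',x'}$, which is at most $Je$.

For a character $\chi$ of $\Gamma$, let $M_\chi\subset\mathcal O_{\widetilde X,\widetilde x}$ be the eigenmodule. It is reflexive of rank one and invertible in codimension $2$, and $\chi\mapsto M_\chi$ is a homomorphism to $\operatorname{Cl}(\mathcal O_{X',x'})$.

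If $M_\chi$ is free, its generator has no zero on the étale locus and is therefore a unit. Since $\Gamma$ fixes $\widetilde x$, this forces $\chi=1$. So the homomorphism is injective, and by the Main Theorem the degree of the cover is at most

$$J\cdot2^{22(d-1)^2Je}.$$

The universal cover of the link is finite. It is therefore induced by a finite Galois cover of an étale neighborhood of $x$, unramified outside $x$. Since $d\ge3$, the last assertion follows. $\square$

We write $\operatorname{mld}_x$ for the infimum of the log discrepancies of the prime divisors whose center is the closed point $x$.

**Theorem 7.** *Fix positive integers $d\ge3$, $e$ and $m$, and a finite set $I$ of nonnegative real numbers. Let $(X,x)$ range over normal germs of dimension $d$ and multiplicity at most $e$. Then the following sets are finite.*

*(a) The set of the numbers $\operatorname{mld}_x(X,\Delta)$, where $X$ is Cohen–Macaulay, $(X,\Delta)$ is log canonical, and $m(K_X+\Delta)$ is an integral divisor which is Cartier in codimension $2$.*

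*(b) The set of the numbers $\operatorname{mld}_x(X,\mathfrak a)$, where $X$ has canonical singularities, $\mathfrak a=\prod\mathfrak a_j^{t_j}$ is a formal product of ideals with $t_j\in I$, and $(X,\mathfrak a)$ is log canonical.*

*Proof.* We first show that $\operatorname{mld}_x(X,\Delta)\le de$ in case (a). This is clear if $X$ is smooth. Otherwise we use the surface section constructed above.

Choose $E_i$ with $Z\cdot E_i<0$. Since $-Z$ is nef, the coefficient of $E_i$ in $Z$ is at most $-Z^2\le e$. By (4), its coefficient in $\Delta_Y$ is at least $-(d-2)e$. By (2), this is also the coefficient in $\Delta_W$ of a component of $F$. That component has center $x$ and log discrepancy at most $1+(d-2)e\le de$.

By the Main Theorem, $Nm(K_X+\Delta)$ is Cartier at $x$ for an integer $N>0$ depending only on $d$ and $e$. So the set in (a) is contained in $\frac1{Nm}\mathbb Z\cap[0,de]$.

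In case (b), $NK_X$ is Cartier and

$$0\le\operatorname{mld}_x(X,\mathfrak a)\le\operatorname{mld}_x(X,0)\le de.$$

By Nakamura's theorem [N, Theorem 1.2], the log discrepancies of the $d$-dimensional log canonical pairs $(X,\mathfrak a)$ with $NK_X$ Cartier and exponents in $I$ have no accumulation point. This proves (b). $\square$

**Example 8.** The exponential growth in $e$ cannot be improved. Define coprime integers $r>a>0$ by the Hirzebruch–Jung continued fraction

$$r/a=[3,\dots,3]$$

of length $l$. Then $r>2^l$, and $r/(r-a)=[2,3,\dots,3,2]$ has $l-1$ entries equal to $3$. The quotient singularity $X$ of type $\frac1r(1,-1,a)$ is terminal of index $r$.

The product of the first two coordinates defines a reduced Cartier divisor on $X$. Its two components are the surface singularities $\frac1r(1,a)$ and $\frac1r(1,r-a)$. A cyclic quotient surface singularity $[b_1,\dots,b_n]$ has multiplicity $2+\sum(b_i-2)$, so these components have multiplicities $l+2$ and $l+1$. Hence $e\le2l+3$, and

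$$r>2^{(e-3)/2}.$$

Products with affine spaces give such examples in every dimension $d\ge3$.

The condition in codimension $2$ is needed even for $K_X$. The log terminal surface singularity $[3,2,\dots,2]$ of length $l$ has multiplicity $3$ and index $2l+1$, and so does its product with any affine space. The Cohen–Macaulay condition is also needed. The vertex of a normal cone over an abelian surface is an isolated log canonical singularity whose local class group has infinite torsion.

## References

[A] F. Ambro, *On the classification of toric singularities*, Contemp. Math. **502** (2009).

[Bl] R. Blache, *Riemann–Roch theorem for normal surfaces and applications*, Abh. Math. Sem. Univ. Hamburg **65** (1995).

[Br] L. Braun, *The local fundamental group of a Kawamata log terminal singularity is finite*, Invent. Math. **226** (2021).

[BFMS] L. Braun, S. Filipazzi, J. Moraga and R. Svaldi, *The Jordan property for local fundamental groups*, Geom. Topol. **26** (2022).

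[CFHR] F. Catanese, M. Franciosi, K. Hulek and M. Reid, *Embeddings of curves and surfaces*, Nagoya Math. J. **154** (1999).

[F] Z. Füredi, *Geometrical solution of an intersection problem for two hypergraphs*, European J. Combin. **5** (1984).

[G] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux (SGA 2)*, North-Holland, 1968.

[HJ] J. Han and C. Jiang, *Total Cartier index of a bounded family*, preprint, 2025.

[HW] C. Huneke and K.-i. Watanabe, *Upper bound of multiplicity of F-rational rings and F-pure rings*, Proc. Amer. Math. Soc. **143** (2015).

[Kk] M. Kawakita, *The index of a threefold canonical singularity*, Amer. J. Math. **137** (2015).

[Kw] Y. Kawamata, Appendix to V. V. Shokurov, *3-fold log flips*, Russian Acad. Sci. Izv. Math. **40** (1993).

[Ko] J. Kollár, *Singularities of the minimal model program*, Cambridge Tracts in Math. **200**, 2013.

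[LW] E. Looijenga and J. Wahl, *Quadratic functions and smoothing surface singularities*, Topology **25** (1986).

[L] L. Lovász, *Flats in matroids and geometric graphs*, in Combinatorial Surveys, Academic Press, 1977.

[N] Y. Nakamura, *On minimal log discrepancies on varieties with fixed Gorenstein index*, Michigan Math. J. **65** (2016).

[NS] Y. Nakamura and K. Shibata, *Shokurov's index conjecture for quotient singularities*, preprint, 2022.

[R] M. Reid, *Canonical 3-folds*, in Journées de Géométrie Algébrique d'Angers, Sijthoff & Noordhoff, 1980.

[XZ] C. Xu and Z. Zhuang, *Uniqueness of the minimizer of the normalized volume function*, Camb. J. Math. **9** (2021).
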